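\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\Eone}{\mathbb{E}_1}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Sym}{Sym}
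\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Kos}{Kos}

\title{Spherical Witt vectors and the universality of the lifting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the problem of lifting a commutative ring to the sphere spectrum is universal: for every local system of perfect complexes on a finite complex there is a finitely generated reduced $\lambda$-ring which lifts to a connective $\Einf$-ring precisely if the local system does. As a result, every element of the positive stable stems is the exact obstruction for some $\lambda$-ring, and the existence of a spherical lift is undecidable. The same construction shows that spherical Witt vectors do not exist for all reduced $\FF_p$-algebras. In answer to a question of Scholze, it also shows that not every prism is realized by a ring spectrum, and that smooth prisms cannot be realized functorially.
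\end{abstract}

\maketitle

The Witt vectors $W(R)$ of a perfect $\FF_p$-algebra $R$ deform it to the $p$-adic integers, and this deformation can be continued all the way to the sphere spectrum $\Ss$. The resulting $\Einf$-ring of \emph{spherical Witt vectors} is due to Lurie \cite{Ell2}; see also \cite{BSY,Antieau}. Nikolaus and Yakerson \cite{NY} identified it with a completion of the monoid algebra $\Ss[R]$. Neither Witt vectors nor monoid algebras require perfectness, so one would like to know how far such lifts extend.

Let $A$ be a torsion free commutative ring and $E$ a connective $\Einf$-ring. An \emph{$\mathbb{E}_n$-lift} of $A$ to $E$ is a connective $\mathbb{E}_n$-$E$-algebra $T$ such that $\pi_0E\otimes_E T\simeq \pi_0E\otimes_\Z A$ as $\pi_0E$-algebras. One general obstruction is known: an $\Einf$-lift to $\Ss$ equips every $p$-completion of $A$ with a lift of Frobenius \cite[Proposition 2.41]{CNY}. Carmeli, Nikolaus and Yuan ask which rings with this structure come from the sphere \cite[Question 1]{CNY}. Szafarczyk \cite{Sz} has developed the obstruction further, and has announced an example that has Frobenius lifts but does not lift to $\tau_{\le 1}\Ss$.

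We show that the question is as hard as the corresponding question for arbitrary families of chain complexes. This holds even for $\lambda$-rings, where the Frobenius lifts are defined integrally and commute. Let $k$ be one of the rings $\Z$ and $\Z[t]$, and accordingly write $E_k$ for $E$ or for $E[t]=E\otimes\Sigma^\infty_+\N$. A \emph{lift to $E$} of a diagram $N$ in the derived $\infty$-category $\mathcal D(k)$ is a diagram $\tilde N$ of bounded below $E_k$-modules with a $\pi_0E_k$-linear equivalence $\pi_0E\otimes_E\tilde N\simeq\pi_0E\otimes_\Z N$.\footnote{Tensor products of modules are derived, and complexes are graded homologically.}

\begin{thm}\label{main}
Let $N$ be a local system of perfect complexes of $k$-modules on a finite complex $X$. There is a finitely generated $\lambda$-ring $A$, free as an abelian group and with $A/p$ reduced for every prime $p$, such that for every connective $\Einf$-ring $E$ the following are equivalent:
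\begin{enumerate}
\item $A$ has an $\Einf$-lift to $E$;
\item $A$ has an $\Eone$-lift to $E$;
\item $N$ has a lift to $E$.
\end{enumerate}
For $E=\Ss$ the lift in \textup{(1)} can be chosen to induce the given Frobenius lifts.
\end{thm}

The ring $A$ is explicit and does not depend on $E$. It is the coordinate ring of a union of affine spaces, glued according to a triangulated manifold. Local systems with only two homology groups already account for all of the positive stable stems:

\begin{cor}\label{stems}
Let $Y$ be a $1$-connective finite spectrum and $\alpha\colon Y\to\Ss$ a map. There is a $\lambda$-ring $A_\alpha$ as in Theorem \ref{main} which lifts to $E$ precisely if the composite $Y\to\Ss\to E$ is null.
\end{cor}

For $n>0$ and $0\ne\alpha\in\pi_n\Ss$ this ring has an $\Einf$-lift to $\tau_{<n}\Ss$, but no $\Eone$-lift to $\tau_{\le n}\Ss$. If $Y$ has type $h+1$ and $\alpha\neq0$, then it lifts to the connective cover of $L_h\Ss$, but not to $\Ss$. So the question cannot be settled in any finite range of stems or of chromatic heights. In fact it has no effective answer.

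\begin{thm}\label{undecidable}
There is no algorithm which decides whether a finitely presented torsion free $\lambda$-ring has an $\Einf$-lift to $\Ss$. The same holds for $\Eone$-lifts.
\end{thm}

Returning to Witt vectors, we find that perfectness cannot be dropped from their spherical theory. Recall that $W(R)$ is torsion free whenever $R$ is reduced, and that it always has a lift of Frobenius.

\begin{thm}\label{witt}
Let $p$ be a prime.
\begin{enumerate}
\item There is a reduced, finitely generated $\FF_p$-algebra $R$ such that $W(R)$ has no $\Eone$-lift to $\Ss$.
\item There is no functor $F$ from finitely generated polynomial $\FF_p$-algebras to connective spectra with a natural equivalence $\Z\otimes F(R)\simeq W(R)$.
\end{enumerate}
\end{thm}

Much of the interest in spherical lifts comes from prisms \cite{BS}. Perfect prisms and Breuil--Kisin prisms arise as $\pi_0$ of absolute or relative topological periodic homology \cite{BMS}. Scholze \cite{Scholze} has asked which prisms can be realized by cyclotomic spectra, and how functorially; see \cite[Section 1.1]{CNY}. We use a weak notion of realization, which makes the negative statements stronger.

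Call a ring spectrum $T$ \emph{even periodic} if $\pi_*T$ is commutative, concentrated in even degrees, and $\pi_2T\otimes_{\pi_0T}\pi_{-2}T\to\pi_0T$ is an isomorphism. The class $v_1\in\pi_{2p-2}(\Ss/p)$ maps to the Hasse invariant in $\pi_{2p-2}(T)/p$, and so defines an ideal $(p,v_1)\subset\pi_0T$. A \emph{realization} of a prism $(C,I)$ is an even periodic $\Eone$-ring $T$ with an isomorphism $\pi_0T\cong C$ such that $(p,v_1)$ contains a power of $I$.

\begin{thm}\label{prisms}
For a bounded prism $(C_0,I)$ the following are equivalent:
\begin{enumerate}
\item $I$ is nilpotent modulo $p$;
\item every bounded prism over $(C_0,I)$ has a realization;
\item the prisms over $(C_0,I)$ whose underlying algebra is a completed polynomial ring $C_0[z_1,\dots,z_n]^\wedge_{(p,I)}$ admit functorial realizations.
\end{enumerate}
\end{thm}

Condition (1) fails whenever $C_0/I$ is nonzero and $p$-torsion free. Thus (2) and (3) fail over $A_{\mathrm{inf}}(\cO_{\mathbb{C}_p})$, over every Breuil--Kisin prism and over the $q$-de Rham prism.

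\begin{remark}
Any reasonable cyclotomic realization gives a realization in our sense. Let $H$ be an $\Einf$-ring with $S^1$-action and even homotopy. Suppose, as in \cite[Sections 6 and 11]{BMS}, that $\pi_0H^{tS^1}=C$, that the Tate filtration on this ring is $I$-adic, and that $\varphi(I)$ dies in $\pi_0H^{tC_p}$. Choose a complex orientation of $H^{hS^1}$ with Euler class $e$. The kernel of $C\to\pi_0H^{tC_p}$ is generated by $[p](e)/e=\sum a_ie^i$. Here $a_ie^i\in I^i$ for all $i$, and $a_ie^i\in(p,v_1)$ for $i<p^2-1$. Hence $I^p\subset(p,v_1)+I^{p^2-1}$, and Nakayama's lemma gives $I^p\subset(p,v_1)$. So $H^{tS^1}$ is a realization.
\end{remark}

Landweber exact theories need not be $\Einf$-rings; see \cite{Goerss} for this realization problem. The proof of Theorem \ref{prisms} shows that it already fails for associative rings and for diagrams of spectra.

\begin{cor}\label{landweber}
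There is a finitely generated torsion free $\lambda$-ring $A$ such that the Landweber exact ring spectrum $KU\otimes A$ admits no $\Eone$-structure. The functor $B\mapsto KU_*(-)\otimes B$ from torsion free rings to homology theories does not lift to the $\infty$-category of spectra.
\end{cor}

The mechanism behind these results is that a single ring can encode a diagram. An $\Eone$-lift of $A$ can be localized, and so it lifts the whole \v{C}ech diagram of a family of elements of $A$. We arrange that this diagram is $N$ up to terms that can be removed. The modules we use are the squarefree modules of Yanagawa \cite{Yanagawa}, and the multigraded computation in Lemma \ref{cech} follows Hochster's computation for Stanley--Reisner rings \cite[Section 5.3]{BH}. The use of Steenrod operations on an annihilator in the proof of Theorem \ref{witt} goes back to Carlsson's solution of Steenrod's problem \cite{Carlsson}. Theorem \ref{main} is in the spirit of Vakil's Murphy's law \cite{Vakil}. Our rings are very singular, and we make no claim about lifting an individual smooth algebra or realizing an individual smooth prism.

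\section{Proofs of the Results}

Let $X$ and $N$ be as in Theorem \ref{main}. We take $X$ to be a simplicial complex of dimension $n$. After a shift, $N$ has Tor-amplitude in $[-r,0]$ for some $r\geq0$. Fix $D\ge 2n+2r+2$, embed $X$ in $\mathbb{R}^{D+1}$ and let $K$ be the boundary of a regular neighbourhood. This is a closed combinatorial $D$-manifold. By general position the projection $K\to X$ is $(D-n)$-connected, and in particular it has a homotopy section. We denote the pullback of $N$ to $K$ again by $N$.

Let $V$ be the set of vertices of $K$, and let $\cK$ be the poset of nonempty faces, regarded as subsets of $V$. The letter $\sigma$ is reserved for faces of dimension $D$. A \emph{diagram} is a covariant functor on $\cK$, and we write $H^s(K;\cF)=\pi_{-s}\lim\cF$. For a diagram of abelian groups this is the cohomology of the simplicial cochain complex with terms $\bigoplus_{\dim\tau=s}\cF(\tau)$.

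For $\rho\in\cK$ let $\cF_{\ge\rho}$ be the diagram that agrees with $\cF$ on the faces containing $\rho$ and vanishes elsewhere. Define $\cF_{\le\rho}$ in the same way using the faces contained in $\rho$. Modules are regarded as constant diagrams. Then $k_{\ge\rho}$ is projective, and a map $\cF\to Q_{\le\rho}$ is the same as a map $\cF(\rho)\to Q$.

The functor $q\colon\cK\to K$ to the underlying $\infty$-groupoid is a localization. So local systems on $K$ form a full subcategory of diagrams, and the right Kan extension $q_*$ restricts to the identity on them. We call a diagram $\cF$ in $\mathcal D(k)$ \emph{negligible} if, for every discrete $k$-module $Q$, the stalks of $q_*(Q\otimes_k\cF)$ have homotopy only in degrees $\le -D$. This implies $H^s(K;Q\otimes_k\cF)=0$ for $s<D$. Negligible diagrams are closed under extensions and desuspension. An arbitrary sum of copies of one negligible diagram is negligible, since the multiplicity can be absorbed into $Q$.

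\begin{lem}\label{negligible}
\begin{enumerate}
\item Suppose that $\cF$ vanishes outside a contractible subcomplex $K'$, and that $H^s(K;Q\otimes_k\cF)=0$ for all discrete $Q$ and all $s<D$. Then $\cF$ is negligible.
\item If $C\in\mathcal D(k)$ has Tor-amplitude $\le0$, then $C_{\ge\rho}$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the diagram $Q\otimes_k\cF$ is right Kan extended from the faces of $K'$. So $q_*(Q\otimes_k\cF)$ is the right Kan extension of $\lim(Q\otimes_k\cF)$ along $*\simeq K'\to K$. Its stalks are limits of copies of this $(-D)$-truncated spectrum.

In (2) the diagram vanishes outside the closed star of $\rho$. Since the link of $\rho$ is a sphere of dimension $D-\dim\rho-1$, we have $\lim(Q\otimes_kC_{\ge\rho})\simeq\Sigma^{-D}Q\otimes_kC$. Now apply (1).
\end{proof}

Next we replace $N$ by a diagram of free modules. As $k$ is noetherian, $N$ is represented by a complex of diagrams $\dots\to\cP_1\to\cP_0\to\dots\to\cP_{-r}$ in which each $\cP_i$ is a finite sum of diagrams $k_{\ge\rho}$. Put $\cM=\coker(\cP_1\to\cP_0)$. It is equivalent to the brutal truncation of $\cP$ to degrees $\geq0$, so there is a cofibre sequence
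\begin{equation}\label{syzygy}
N\longrightarrow\cM\longrightarrow(\cP_{-1}\to\dots\to\cP_{-r})
\end{equation}
with $\cP_{-1}$ placed in degree $0$. The third term is negligible by Lemma \ref{negligible}.

\begin{lem}\label{module}
\begin{enumerate}
\item The $k$-modules $\cM(\tau)$ are finite free, and the transition maps are split injective.
\item If $N$ lifts to $E$, then so does $\cM$.
\end{enumerate}
\end{lem}

\begin{proof}
For discrete $Q$ we have $\operatorname{Tor}_1^k(Q,\cM(\tau))=H_1(Q\otimes_kN(\tau))=0$. So $\cM(\tau)$ is finite projective, and over $\Z$ or $\Z[t]$ such modules are free. Consider the exact sequence
\[
0\to H_0(Q\otimes_kN)\to Q\otimes_k\cM\to Q\otimes_k\cP_{-1}.
\]
The transition maps are bijective on the left and injective on the right, hence injective in the middle. Thus the transition maps of $\cM$ have flat cokernels, and split.

For (2) let $N_i$ be the brutal truncation of $\cP$ to degrees $\ge i$. Then $N_{-r}=N$, $N_0\simeq\cM$ and $N_{i+1}=\cofib(\Sigma^i\cP_i\to N_i)$. A lift $\tilde N_i$ is $i$-connective, with $\pi_i\tilde N_i=\pi_i(\pi_0E\otimes_\Z N_i)$. So the map $\Sigma^i\cP_i\to N_i$ lifts to a map from a sum of diagrams $\Sigma^i(E_k)_{\ge\rho}$ to $\tilde N_i$. Its cofibre lifts $N_{i+1}$.
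\end{proof}

We now define the ring. Put $\cM(\varnothing)=0$. For a face $\tau$, possibly empty, let
\[
\cR(\tau)=k\oplus\cM(\tau)\oplus\bigoplus_{\sigma\supset\tau}\Sym_k^{\ge2}\cM(\sigma)\ \subset\ \prod_{\sigma\supset\tau}\Sym_k\cM(\sigma),
\]
where the first two summands are embedded diagonally. This is a subring, and it is functorial in $\tau$. If $\tau\subset V$ is not a face, let $\cR(\tau)$ be the zero ring. Set
\[
A=\bigoplus_{a\in\N^V}\cR(\supp a)\,x^a\ \subset\ \prod_\sigma\big(\Sym_k\cM(\sigma)\big)[x_v: v\in\sigma].
\]
We choose a basis of each $\cM(\sigma)$, so that the right-hand side is a product of polynomial rings over $\Z$. The symmetric degree gives a decomposition $A=A^{\le1}\oplus A^{\ge2}$ of modules over $k[x_v:v\in V]$. The first summand is finitely generated, and the second is a sum of copies of the modules $k[x_v:v\in\sigma]$.

\begin{lem}\label{ring}
The ring $A$ is a finitely generated $\lambda$-ring, it is free over $k$, and every $A/p$ is reduced. If $\cM$ lifts to $E$, then $A$ has an $\Einf$-lift to $E$. For $E=\Ss$ this lift induces the given Frobenius lifts.
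\end{lem}

\begin{proof}
As a $k$-algebra, $A$ is generated by the $x_v$, by module generators of $A^{\le1}$, and by bases of the modules $\Sym^2\cM(\sigma)$ and $\Sym^3\cM(\sigma)$. By Lemma \ref{module}(1) it is free over $k$, and its inclusion into the product of polynomial rings is $k$-linearly split. So this inclusion stays injective modulo $p$, and $A/p$ is reduced.

Let $\psi^p$ be the endomorphism of the product that raises all variables, including $t$, to the $p$-th power. It preserves the part of $A$ of symmetric degree $0$, and it sends positive symmetric degrees to degrees $\ge2$. Hence it preserves $A$, where it lifts Frobenius by the injectivity just noted. The $\psi^p$ commute, so they define a $\lambda$-structure by Wilkerson's theorem \cite{Wilkerson}.

Let $\tilde\cM$ be a lift of $\cM$, with $\tilde\cM(\varnothing)=0$. Lifting the basis of $\cM(\sigma)$ gives an equivalence $\tilde\cM(\sigma)\simeq E_k^{m_\sigma}$. Truncating the graded monoid algebra $E_k[\N^{m_\sigma}]$ to weights $\le1$ then gives an $\Einf$-map to the trivial square zero extension $E_k\oplus\tilde\cM(\sigma)$. The pullback
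\[
\tilde\cR(\tau)=\big(E_k\oplus\tilde\cM(\tau)\big)\times_{\prod_{\sigma\supset\tau}(E_k\oplus\tilde\cM(\sigma))}\prod_{\sigma\supset\tau}E_k[\N^{m_\sigma}]
\]
lifts $\cR(\tau)$. Extended by the zero ring, it is a functor from the poset $2^V$ to $\Einf$-$E_k$-algebras. By \cite[Theorem 2.4.3.18]{HA} this is the same as a lax symmetric monoidal functor from $(2^V,\cup)$ to $E_k$-modules. We precompose with the monoid map $\supp\colon(\N^V,+)\to(2^V,\cup)$ to get an $\N^V$-graded $\Einf$-algebra. Its underlying algebra lifts $A$.

By construction the inclusion of $A$ into the product of polynomial rings lifts to an $\Einf$-map to the product of the corresponding monoid algebras. For $E=\Ss$ the Frobenius lifts of the latter are the $\psi^p$, so the last claim follows by naturality.
\end{proof}

Write $x_\tau=\prod_{v\in\tau}x_v$, and let $\cO$ be the \v{C}ech diagram $\cO(\tau)=A[x_\tau^{-1}]$.

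\begin{lem}\label{cech}
There is an exact sequence of diagrams of free $k$-modules
\[
0\to k\oplus\cM\oplus\cJ\to\cO\to\cI\to0 .
\]
Here $k\to\cO$ is the unit, $\cJ$ is negligible, and $\cI=\bigoplus_{\rho\in\cK}(Q_\rho)_{\le\rho}$ for certain free modules $Q_\rho$.
\end{lem}

\begin{proof}
The diagram $\cO$ is $\Z^V$-graded. For $a\in\Z^V$ let $a_+$ and $a_-$ be the sets of vertices where $a$ is positive and negative, and put $\rho=a_+\cup a_-$. Then
\[
\cO_a(\tau)=\begin{cases}\cR(\tau\cup a_+)&\text{if }a_-\subset\tau,\\0&\text{otherwise.}\end{cases}
\]
Only finitely many different diagrams occur, so we may treat each degree separately. In degree $0$ we have
\[
\cO_0=\cR=k\oplus\cM\oplus\bigoplus_\sigma\big(\Sym^{\ge2}\cM(\sigma)\big)_{\le\sigma},
\]
and the last summand goes into $\cI$. Now let $a\neq0$. We may assume that $\rho$ is a face, since otherwise $\cO_a=0$. Then $\cO_a$ vanishes outside the closed star of $\rho$.

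Suppose that $a_+$ contains a vertex $v$. Adding $v$ to $\tau$ does not change $\cO_a(\tau)$. So the cochain complex of $\cO_a$, augmented by the term for $\tau=\varnothing$, is the cone of an isomorphism up to shift. If $a_-\ne\varnothing$, the additional term is zero and $\cO_a$ is negligible by Lemma \ref{negligible}(1). If $a_-=\varnothing$, the additional term is $\cR(\rho)$. In that case the surjection $\cO_a\to\cR(\rho)_{\le\rho}$ induces an isomorphism on cohomology with any coefficients. Its target goes into $\cI$, and its kernel is negligible by the same lemma.

Finally suppose that $a_+=\varnothing$, so that $\cO_a=\cR_{\ge\rho}$. We show that each of its summands is negligible. For $k_{\ge\rho}$ this is Lemma \ref{negligible}(2). The local system $N$ is constant on the faces containing $\rho$. So by \eqref{syzygy}, $\cM_{\ge\rho}$ is an iterated extension of $N(\rho)_{\ge\rho}$ and of nonpositive shifts of diagrams $k_{\ge\rho'}$, to which Lemma \ref{negligible}(2) applies. The diagram $(k_{\le\sigma})_{\ge\rho}$ equals $k_{\ge\sigma}$ if $\rho=\sigma$. Otherwise it is supported on $\sigma$ and has a contractible cochain complex.
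\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(3)\Rightarrow(1)$ and the last sentence follow from Lemmas \ref{module} and \ref{ring}, and $(1)\Rightarrow(2)$ is clear.

$(2)\Rightarrow(3)$: Let $T$ be an $\Eone$-lift. The ring $\pi_*T=\pi_*E\otimes_\Z A$ is graded commutative. So Ore localization \cite[Section 7.2.3]{HA} gives a diagram $\cT(\tau)=T[x_\tau^{-1}]$ of left $T$-modules under $T$. If $k=\Z[t]$, then $E_k$ is the free $\Eone$-$E$-algebra on one generator, and $t\in A$ gives a map $E_k\to T$. In both cases $\cT$ is a diagram of free $E_k$-modules which lifts $\cO$. From now on we only use this diagram and its unit, and we write $E$ for $E_k$.

The cofibre of the unit $E\to\cT$ is a diagram of free modules lifting $\cO/k$. A map from it to a diagram $Q_{\le\rho}$ is determined by an arbitrary map on its value at $\rho$. Hence the surjection $\cO/k\to\cI$ lifts. The fibre $\cU$ of such a lift is a lift of $\cM\oplus\cJ$.

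Put $L=n+r$ and $E'=\tau_{\le L}E$. Call an $E'$-module \emph{short} if its homotopy lies in degrees $[0,L]$. For short $Q$ define a local system on $K$ by
\[
G(Q)=\tau_{\ge-r}\,q_*(Q\otimes_E\cU).
\]
If $Q$ is discrete, then $Q\otimes_E\cU=Q\otimes_k(\cM\oplus\cJ)$. By \eqref{syzygy} there is then a natural map $Q\otimes_kN\to q_*(Q\otimes_E\cU)$ with $(-D)$-truncated cofibre. Thus
\begin{equation}\label{discrete}
G(Q)\simeq Q\otimes_kN\qquad\text{for discrete }Q.
\end{equation}
For any short $Q$, the Postnikov filtration of $Q$ shows that $q_*(Q\otimes_E\cU)$ has homotopy only in degrees $\ge-r$ and in degrees $\le L-D\le-r-2$. Because of the gap in degree $-r-1$, the functor $G$ preserves fibre sequences of short modules. By \eqref{discrete} and the Postnikov filtration it also preserves direct sums.

Let $B(Q)$ be the cofibre of the assembly map $Q\otimes_{E'}G(E')\to G(Q)$. It is $(-r)$-connective, and it vanishes when $Q$ is free. For any short $Q$ choose a $\pi_0$-surjection onto $Q$ from a free module. Its fibre $Q_1$ is again short, and $B(Q)\simeq\Sigma B(Q_1)$. Repeating this shows that $B(Q)$ is arbitrarily connective, hence zero. Taking $Q=\pi_0E$ we get
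\[
\pi_0E\otimes_{E'}G(E')\simeq\pi_0E\otimes_kN .
\]
So $G(E')$ lifts $N$ to $E'$. Its stalks are bounded below, and therefore perfect of Tor-amplitude in $[-r,0]$, like their reductions. We restrict it to $X$ along the homotopy section.

It remains to pass from $E'$ to $E$. If $P$ and $P'$ are perfect $E$-modules of Tor-amplitude in $[-r,0]$, then the fibre of
\[
\map_E(P,P')\to\map_{E'}(E'\otimes_EP,E'\otimes_EP')
\]
is $\map_E(P,\tau_{>L}E\otimes_EP')$, which is $(n+1)$-connective. A perfect $E'$-module of this amplitude is built from finite projective modules placed in degrees $-r,\dots,0$. These lift to $E$, and by the estimate so do the attaching maps. Moreover, base change to $E'$ detects equivalences of perfect modules. Hence the map from the space of such $E$-modules to the space of such $E'$-modules is surjective on $\pi_0$ and $(n+1)$-connected on path spaces. Since $\dim X=n$, our local system lifts along it.
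\end{proof}

For the applications let $\zeta\in H^d(X;k)$ with $d\ge3$, and consider the local system
\[
N_\zeta=\cofib(\zeta\colon\Sigma^{-d}k\to k).
\]
A \emph{twisted lift} of $\zeta$ to $E$ consists of a local system $\cL$ of free $E_k$-modules of rank one, a trivialization of $\pi_0\cL$, and a class in $H^d(X;\cL)$ that maps to $\zeta$ in $H^d(X;\pi_0E_k)$.

\begin{lem}\label{twisted}
If $\zeta$ has a twisted lift to $E$, then $N_\zeta$ lifts to $E$. If $N_\zeta$ lifts to $E$, then $\zeta$ has a twisted lift to $\tau_{\le d-3}E$.
\end{lem}

\begin{proof}
For the first claim take the cofibre of the given class $\Sigma^{-d}E_k\to\cL$. For the second we may assume that $E$ is $(d-3)$-truncated. A stalk of a lift $\tilde N$ has one cell in degree $1-d$ and one in degree $0$, attached by an element of $\pi_{d-2}E_k=0$. Hence $\cL_0=\tau_{\ge0}\tilde N$ and $\cL_1=\Sigma^{d-1}\tau_{<0}\tilde N$ have free stalks of rank one, and $\tilde N$ is the cofibre of a map $\Sigma^{-d}\cL_1\to\cL_0$. Base change to $\pi_0E$ turns this into the Postnikov decomposition of $\pi_0E\otimes_\Z N_\zeta$, which is classified by $\zeta$. So we can take $\cL=\cL_0\otimes\cL_1^{-1}$.
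\end{proof}

\begin{proof}[Proof of Corollary \ref{stems}]
For large $d$ there is a $(d-1)$-connected finite complex $X$ of dimension $\le2d-2$ with $\Sigma^\infty X\simeq\Sigma^d\cofib(\alpha)$. Let $\zeta\in H^d(X;\Z)$ be dual to the bottom cell, and let $A_\alpha$ be the ring attached to $N_\zeta$. The composite $Y\to E$ is null precisely if $\zeta$ lifts to $E^d(X)$. In that case $N_\zeta$ lifts to $E$.

Conversely, if $N_\zeta$ lifts, then $\zeta$ has a twisted lift to $\tau_{\le d-3}E$. The twist is trivial, since $X$ is $(d-1)$-connected. The obstructions to lifting further to $E^d(X)$ lie in $H^{d+j+1}(X;\pi_jE)$ for $j\ge d-2$, and these groups vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{undecidable}]
By a theorem of Denef \cite{Denef}, no algorithm decides whether a system of polynomial equations over $\FF_2[t]$ has a solution in $\FF_2[t]$. After adding variables, such a system consists of equations of the forms $z_i+z_j=z_l$, $z_iz_j=z_l$ and $z_i=f$ with $f\in\FF_2[t]$. It is therefore equivalent to a bilinear system
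\begin{equation}\label{bilinear}
\sum_{i,j}\gamma^e_{ij}\,u_iw_j=\sum_lf^e_l\,t^l\qquad(e=1,\dots,h),
\end{equation}
with $\gamma^e_{ij},f^e_l\in\{0,1\}$ and unknowns $u_i,w_j\in\FF_2[t]$. Indeed, the equations $u_0w_0=1$ and $u_iw_0+u_0w_i=0$ force $u_0=w_0=1$ and $u_i=w_i$.

Let $X_0$ be a wedge of $2$-spheres $a_i$, $6$-spheres $b_j$ and $5$-spheres $c_l$. Let $X$ be obtained by attaching, for each $e$, an $8$-cell along
\[
\theta_e=\sum_{i,j}\gamma^e_{ij}[a_i,b_j]+\sum_lf^e_l\,(c_l\circ\eta^2)\in\pi_7X_0 .
\]
Take $k=\Z[t]$, and let $\zeta\in H^5(X;k)$ have the value $t^l$ on $c_l$. We claim that $N_\zeta$ lifts to $\Ss$ precisely if \eqref{bilinear} is solvable.

Let $E$ be $\Ss$ or $\tau_{\le2}\Ss$, so that $\pi_1E_k=\FF_2[t]\eta$ and $\pi_2E_k=\FF_2[t]\eta^2$. Twisted lifts of $\zeta$ correspond to maps from $X$ to
\[
\cY=(\Omega^\infty\Sigma^5E_k)_{h\mathrm{SL}_1(E_k)}
\]
whose composite to $K(k,5)$ is $\zeta$. The zero section gives a splitting $\pi_m\cY=\pi_mB\mathrm{SL}_1(E_k)\oplus\pi_{m-5}E_k$. Given $u_i,w_j\in\FF_2[t]$, define $X_0\to\cY$ by sending $a_i$ to $u_i\eta$ in the first summand, and $b_j$ and $c_l$ to $w_j\eta$ and $t^l$ in the second.

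The image of $[a_i,b_j]$ lies in the second summand. It is the obstruction to extending the class $w_j\eta$ from $S^2\vee S^6$ to $S^2\times S^6$, with the twist pulled back from $S^2$. The twisted cochains of $S^2$ form the fibre of $u_i\eta\colon E_k\to\Sigma^{-1}E_k$, so this obstruction is $u_iw_j\eta^2$. Thus $\theta_e$ maps to
\[
\Big(\sum_{i,j}\gamma^e_{ij}u_iw_j+\sum_lf^e_lt^l\Big)\eta^2 ,
\]
and the map extends over $X$ precisely if $(u,w)$ solves \eqref{bilinear}. For $E=\Ss$ we see that a solution gives a twisted lift. For $E=\tau_{\le2}\Ss$ the space $B\mathrm{SL}_1(E_k)$ is $3$-truncated. So every twisted lift restricts on $X_0$ to a map of the above form, and gives a solution. The claim follows from Lemma \ref{twisted} with $d=5$.

By Theorem \ref{main}, the ring $A$ attached to $N_\zeta$ has an $\Einf$-lift, or equivalently an $\Eone$-lift, to $\Ss$ precisely if \eqref{bilinear} is solvable. It remains to note that $A$ can be computed from \eqref{bilinear}. Fixed simplicial models of the Whitehead product and of $\eta^2$ give a triangulation of $X$. A second derived neighbourhood gives $K$ and a cocycle representing $\zeta$ on it. The simplicial chains $\tau\mapsto C_*(\tau;k)$ resolve the constant diagram by sums of diagrams $k_{\ge\rho}$, so for $\cP$ we can take the cone of the cap product with this cocycle. This gives finitely many explicit generators of $A$ inside a product of polynomial rings. A presentation of $A$ and the operations $\psi^p$ are then found with Gr\"obner bases over $\Z$.
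\end{proof}

The remaining results use a single ring for each prime $p$. Let $k=\Z$, $d=2p$ and
\[
X=S^d\cup_{\alpha_1}e^{d+2p-2}\cup_pe^{d+2p-1},
\]
where $\alpha_1=\eta$ if $p=2$. Up to a shift, the Spanier--Whitehead dual of $X$ is the cofibre of $v_1\colon\Ss^{2p-2}\to\Ss/p$. Let $\zeta\in H^d(X;\Z)$ and $\omega\in H^{d+2p-1}(X;\Z)=\Z/p$ be generators, and let $N=N_\zeta$. The map $K\to X$ induces an isomorphism on cohomology in degrees $<2d$.

The composite $\Z\to N\to\cM$ defines a global section $m$ of $\cM$. By the exact sequence in the proof of Lemma \ref{module}, it spans a direct summand of each $\cM(\tau)$. We modify the construction by putting $\cM(\varnothing)=\Z m$, and from now on $A$ denotes the resulting ring, which contains $m$. The diagram $\cO$ on $\cK$ is unchanged, and the first sentence of Lemma \ref{ring} holds with the same proof. We extend $\cO$ to $\cK_+=\cK\cup\{\varnothing\}$ by $\cO(\varnothing)=A$.

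\begin{lem}\label{gap}
Let $Q$ be an abelian group.
\begin{enumerate}
\item $H^s(K;Q\otimes\cO)=0$ for $d<s<d+2p-2$.
\item The map $m\colon H^s(K;Q)\to H^s(K;Q\otimes\cO)$ is zero for $s=d$, and injective for $d<s<d+2p$.
\end{enumerate}
\end{lem}

\begin{proof}
The diagram $Q\otimes\cI$ has cohomology only in degree $0$. So for $2\le s<D$, Lemma \ref{cech} and \eqref{syzygy} give
\[
H^s(K;Q\otimes\cO)=H^s(K;Q)\oplus H^s(K;Q\otimes N).
\]
Both claims can be read off from the exact sequence
\[
H^{s-d}(K;Q)\xrightarrow{\zeta}H^s(K;Q)\xrightarrow{m}H^s(K;Q\otimes N)\to H^{s-d+1}(K;Q),
\]
because $H^i(K;Q)=0$ for $0<i<d$ and for $d<i<d+2p-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{witt}]
Let $\cW$ be a diagram of connective spectra on $\cK_+$ whose $\FF_p$-homology is concentrated in degree $0$. We claim that $\cO/p$ is not a retract of $H_0(\cW;\FF_p)$. Suppose that it is, and lift the class of $m$ to a map $\Ss\to\cW(\varnothing)$. This induces a map $\Ss^K\to\lim_\cK\cW$. As the limits are finite, its effect on $\FF_p$-homology is
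\[
m\colon H^*(K;\FF_p)\to H^*(K;\cO/p)\subset H^*(K;H_0(\cW;\FF_p)).
\]
The kernel is therefore closed under Steenrod operations. By Lemma \ref{gap}(2) it contains $\zeta$, but not the nonzero class $P^1\zeta$ (or $\mathrm{Sq}^2\zeta$ if $p=2$). This proves the claim.

Since $\psi^p(x_\tau)=x_\tau^p$, the diagram $\cO$ consists of $\delta$-rings. So the reduction map factors naturally as $\cO\xrightarrow{s}W(\cO/p)\to\cO/p$.

For (1) take $R=A/p$. If $T$ were an $\Eone$-lift of $W(R)$, then $\cW(\tau)=T[s(x_\tau)^{-1}]$ would have $\FF_p$-homology $W(R)[s(x_\tau)^{-1}]/p$. This diagram has $\cO/p$ as a retract, contrary to the claim.

For (2) choose a simplicial resolution $P_\bullet\to\cO/p$ of diagrams on $\cK_+$ in which every $P_i(\tau)$ is a finitely generated polynomial $\FF_p$-algebra. It is built by induction on $\tau$, by attaching cells to $\operatorname{colim}_{\rho\subsetneq\tau}P_\bullet(\rho)$. Finitely many cells in each degree suffice, since all the rings are noetherian. On underlying sets $W$ is a countable power, so $W(P_\bullet)\to W(\cO/p)$ is again a resolution. Given $F$, the diagram $\cW=|F(P_\bullet)|$ thus has integral homology $W(\cO/p)$, concentrated in degree $0$. This is $p$-torsion free because $\cO/p$ is reduced, and we again contradict the claim.
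\end{proof}

Let $C_0$ be a ring which is classically complete with respect to a finitely generated ideal, possibly zero. For a free abelian group $M$ write $\widehat M$ for the completion of $C_0\otimes M$. This is an additive functor, and it agrees with $C_0\otimes M$ when $M$ has finite rank.

\begin{prop}\label{hasse}
Let $T$ be an even periodic homotopy ring spectrum with $\pi_0T=\widehat A$. Suppose that there is a diagram of spectra $\cT$ on $\cK_+$ with $\cT(\varnothing)=T$ whose homotopy groups form the diagram $\pi_*T[x_\tau^{-1}]$. This is the case if $T$ is an $\Eone$-ring. Then every $f\in C_0$ that lies in $(p,v_1)\subset\widehat A$ is divisible by $p$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{completion}
H^s(K;C_0\otimes\cO)\xrightarrow{\ \cong\ }H^s(K;\pi_0\cT)\qquad\text{for }0<s<D.
\end{equation}
We have $x_\tau=0$ when $\tau$ is not a face. So both cochain complexes are \v{C}ech complexes for the elements $x_v$. The map is therefore the colimit over $j$ of the maps on $H^{s+1}$ induced by
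\[
C_0\otimes\Kos(x^j;A)\to\widehat{\Kos(x^j;A)},
\]
where $\Kos$ is the cohomological Koszul complex. The complex $\Kos(x^j;A^{\le1})$ has finitely generated cohomology, so it is homotopy equivalent to a bounded complex of finite free groups. The complex $\Kos(x^j;A^{\ge2})$ has free cohomology concentrated in degrees $>D$, and is homotopy equivalent to this cohomology. Additive functors preserve homotopy equivalences, which proves \eqref{completion}.

Multiplication by $m$ gives a map from the constant diagram $T$ to $\cT$. It induces a map from the Atiyah--Hirzebruch spectral sequence for $T^*(K)$ to the spectral sequence
\[
E_2^{s,j}=\pi_jT\otimes_{\widehat A}H^s(K;\pi_0\cT)\Longrightarrow\pi_{j-s}\lim\nolimits_\cK\cT .
\]
In the former, $\zeta$ survives to $E_{2p-1}$ and $d_{2p-1}\zeta=v_1\omega$ up to a unit. This follows by pullback from $X$, using the description of its dual. By Lemma \ref{gap}(2) we have $\zeta m=0$. Hence $v_1\omega m$ vanishes in $E_{2p-1}^{d+2p-1,\,2p-2}$.

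As $T$ is even, an earlier differential into this spot has odd length between $3$ and $2p-3$. Its source then has $d+2\le s\le d+2p-4$, and is zero by Lemma \ref{gap}(1) and \eqref{completion}. So $v_1\omega m=0$ already on the $E_2$-page. Since also $p\omega=0$, the ideal $(p,v_1)$ annihilates $\omega m\in H^{d+2p-1}(K;\pi_0\cT)$. In particular $f\omega m=0$. By \eqref{completion} and Lemma \ref{gap}(2) this gives $f\omega=0$ in $H^{d+2p-1}(K;C_0)=C_0/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prisms}]
$(1)\Rightarrow(2),(3)$: the $\Z$-algebra $C[u^{\pm1}]$ with $|u|=2$ is a functorial realization.

For the converses, recall that $C_0$ is classically $(p,I)$-complete. If $P$ is a $\delta$-ring which is free over $\Z$, then $(\widehat P,I\widehat P)$ is a bounded prism over $(C_0,I)$ \cite[Lemma 3.7]{BS}.

$(2)\Rightarrow(1)$: apply Proposition \ref{hasse} to a realization of $\widehat A$. It shows that a power of $I$ lies in $pC_0$.

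$(3)\Rightarrow(1)$: it suffices again to realize $\widehat A$. Choose a cofibrant simplicial resolution $P_\bullet\to A$ by finitely generated polynomial rings over $\Z$. The map $W_2(P_\bullet)\to P_\bullet\times_AW_2(A)$ is a trivial fibration, since on underlying simplicial sets it is $P_\bullet\times P_\bullet\to P_\bullet\times A$. So the $\delta$-structure $A\to W_2(A)$ lifts to a simplicial $\delta$-structure on $P_\bullet$. Then $\widehat P_\bullet$ is a simplicial object in the category of prisms appearing in (3). The map $\widehat P_\bullet\to\widehat A$ is a chain homotopy equivalence, because $P_\bullet\to A$ is one.

Let $F$ be a functorial realization and put $T=|F(\widehat P_\bullet)|$. This is an $\Eone$-ring under $F(C_0)$. By periodicity,
\[
\pi_*F(\widehat P_\bullet)=\pi_*F(C_0)\otimes_{C_0}\widehat P_\bullet .
\]
So the skeletal spectral sequence collapses and gives $\pi_*T=\pi_*F(C_0)\otimes_{C_0}\widehat A$. The condition on $v_1$ is inherited from $F(C_0)$. Hence $T$ is a realization of $\widehat A$.
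\end{proof}

\begin{proof}[Proof of Corollary \ref{landweber}]
Take $C_0=\Z$ with the zero ideal and $T=KU\otimes A$, so that $(p,v_1)$ is the unit ideal. Either an $\Eone$-structure on $T$, or a lift of the functor evaluated on $\cO$, would provide a diagram $\cT$ as in Proposition \ref{hasse}. Then $1\in\Z$ would be divisible by $p$.
\end{proof}

\end{document}
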